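\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Vol}{Vol}

\title[Holomorphic functions and positive Ricci curvature]
{Holomorphic functions on complete K\"ahler surfaces with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
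We prove that a complete noncompact K\"ahler surface whose Ricci curvature is nonnegative, and positive at one point, carries a nonconstant holomorphic function. No assumption is made on volume growth, curvature decay or topology.
\end{abstract}
\maketitle

\section{Introduction}

A complete noncompact Riemann surface of positive curvature is conformal to the plane. In higher dimensions, Greene and Wu proved that a complete noncompact K\"ahler manifold of positive sectional curvature is Stein \cite{GW}. A long-standing problem is to decide how much of this function theory survives when only the Ricci curvature is positive; see \cite{Wu} for this circle of problems. Such a manifold may contain compact curves, so the most one can hope for is holomorphic convexity. The first question is more basic.

\begin{question}\label{q:main}
Does every complete noncompact K\"ahler manifold with positive Ricci curvature carry a nonconstant holomorphic function?
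\end{question}

When the bisectional curvature is positive, Busemann functions give strictly plurisubharmonic weights, and $L^2$ estimates then give holomorphic functions; see \cite{Wu,NT}. Much more is now known in that setting. For surfaces we refer to Datar--Pingali--Seshadri \cite{DPS} and J.~Wu \cite{JWu}, and a proof of Yau's uniformization conjecture has been announced in \cite{OAI}. Under a Ricci bound, Busemann functions are only known to be subharmonic, and this source of weights is lost.

Work on positive Ricci curvature has concentrated on Yau's compactification problem \cite[Problem~71]{Yau82}. Mok \cite{Mok} proved quasi-projectivity assuming Euclidean volume growth, quadratic decay of the scalar curvature and finiteness of the top Ricci integral. Liu \cite{Liu} proved it assuming Euclidean volume growth and quadratic curvature decay. Very recently, Dai and Liu \cite{DL} showed that Euclidean volume growth alone suffices. Without a volume assumption, Liu and Zhu \cite{LZ} found examples with no compactification in every dimension at least three. As far as we know, Question~\ref{q:main} has remained open for surfaces.

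We answer it in complex dimension two. It is enough that the Ricci curvature be positive at a single point.

\begin{theorem}\label{thm:main}
Let $(M,\omega)$ be a connected complete noncompact K\"ahler surface. If $\Ric\geq0$ on $M$ and $\Ric>0$ at some point, then $M$ carries a nonconstant holomorphic function.
\end{theorem}

Positivity at one point cannot be dropped, even if the scalar curvature is positive everywhere; see Remark~\ref{rem:sharp}. We do not prove holomorphic convexity, and we make no claim in higher dimensions.

The proof studies the field $\cK$ of quotients of pluri-anticanonical sections. We put no growth condition on the sections. Suppose first that $\trdeg_\C\cK\geq3$. Then there are sections vanishing to very high order at a given point. Either they give a weight that produces a holomorphic function, or they force an open subset of $M$ to be covered by algebraic curves. In the second case a generically finite cover of $M$ maps to an open Riemann surface, and we again obtain a function.

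If $\trdeg_\C\cK=2$, then the complement of an analytic subset of $M$ is an open subset of a projective surface $X$. We show that every positive $dd^c$-closed current carried by the rest of $X$ is a divisor. A Hodge index argument at infinity, which uses the Riemannian consequences of $\Ric\geq0$, shows that one of these divisors is nef. It can be chosen so that
\begin{equation}\label{eq:intro}
D\cdot H=1,\qquad \Lambda D^2-kK_X\cdot D\geq1,
\end{equation}
where $H$ is a fixed big and nef class. The main point is that $k$ and $\Lambda$ do not change when $X$ is blown up. This matters because infinitely many curves of $M$ may be contracted in $X$. We pass to a limit along an infinite tower of blow-ups. If the self-intersections stay away from zero, we obtain a plurisubharmonic weight on $M$. If they tend to zero, we obtain a ruling with a fibre that misses $M$.

Section~\ref{sec:prelim} contains the conventions and the results we quote. Section~\ref{sec:trans} treats the case $\trdeg_\C\cK\geq3$. Section~\ref{sec:models} constructs the projective models, Section~\ref{sec:nef} proves \eqref{eq:intro}, and Section~\ref{sec:proof} completes the proof. Appendices~\ref{app:dep} and~\ref{app:vol} contain two lemmas that do not involve curvature.

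\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is as in Theorem~\ref{thm:main}, and $o$ is a point where $\Ric>0$.

\subsection*{Conventions and $L^2$ estimates}
We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\FS=dd^c\log(1+|z|^2)$ for the Fubini--Study form of $\PP^2\supset\C^2$. The normalized Ricci form $\rho\geq0$ is the Chern form of $K_M^{-1}$. Set
\[
\cR_m=H^0(M,K_M^{-m}),\qquad
\cK=\{s/t:\ s,t\in\cR_m,\ t\neq0,\ m\geq0\}.
\]
Then $\cK$ is a subfield of the field of meromorphic functions on $M$. If $\sigma_1,\dots,\sigma_r\in\cR_m$ are not all zero, then
\begin{equation}\label{eq:PL}
m\rho+dd^c\log\sum|\sigma_i|^2\geq0.
\end{equation}
Away from the common zeros, the left side is the pullback of the Fubini--Study form by $[\sigma_1:\dots:\sigma_r]$.

We use the H\"ormander--Demailly theorem \cite[Th\'eor\`eme~5.1]{Dem} in the following form. Let $E$ be a Hermitian line bundle on a K\"ahler surface that admits a complete K\"ahler metric. Let $\psi$ be quasi-plurisubharmonic, with $\Theta=c_1(E)+dd^c\psi\geq0$. Let $\alpha$ be a $\bar\partial$-closed $E$-valued $(2,1)$-form, and suppose $\Theta\geq c\,\omega$ near $\supp\alpha$, where $c>0$. Then $\bar\partial g=\alpha$ has a solution with
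\begin{equation}\label{eq:hormander}
\int|g|^2e^{-\psi}\leq \frac Cc\int|\alpha|^2e^{-\psi},
\end{equation}
provided the right side is finite. Here $C$ is an absolute constant.

\begin{lemma}\label{lem:L2}
Let $m\geq0$, and let $\psi$ be quasi-plurisubharmonic on $M$ with $\Theta=(m+1)\rho+dd^c\psi\geq0$. Suppose that $\Theta\geq c\,\omega>0$ near a point $x$, and that $e^{-\psi}$ is locally integrable on a punctured neighbourhood of $x$. Then for every holomorphic germ $\sigma$ of $K_M^{-m}$ at $x$ there is $s\in\cR_m$ such that $|s-\sigma|^2e^{-\psi}$ is integrable near $x$ and $|s|^2e^{-\psi}$ is locally integrable on $M\setminus\{x\}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff with small support that equals one near $x$. Apply \eqref{eq:hormander} with $E=K_M^{-m-1}$ and $\alpha=\bar\partial(\chi\sigma)$, and put $s=\chi\sigma-g$.
\end{proof}

Let $z$ be coordinates centred at a point, and let $h$ be holomorphic with $|h|^2e^{-\psi}$ integrable there. If $\psi\leq4\log|z|+C$, then $h(0)=0$. If $\psi\leq6\log|z|+C$, then also $dh(0)=0$.

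Apply Lemma~\ref{lem:L2} at $o$ with $\psi=6\chi\log|z|$, where $\chi$ is a cutoff supported in $\{\rho>0\}$, and with $m=k$ large. We can then prescribe $1$-jets at $o$. We fix once and for all $k\geq1$ and $s_0,s_1,s_2\in\cR_k$ such that $s_0(o)\neq0$ and
\begin{equation}\label{eq:F}
F=(f_1,f_2)=(s_1/s_0,\ s_2/s_0)
\end{equation}
is a coordinate system at $o$. In particular, $\trdeg_\C\cK\geq2$.

\begin{corollary}\label{cor:criteria}
Each of the following conditions implies that $M$ carries a nonconstant holomorphic function.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item There is a plurisubharmonic function $u$ on $M$ with $dd^cu\geq c\,\omega>0$ on some nonempty open set.
\item For some $l\geq1$, two sections $\sigma_1,\sigma_2\in\cR_l$ have an isolated common zero at a point $x$ where $\rho>0$, and both vanish there to order at least $6l$.
\end{enumerate}
\end{corollary}

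\begin{proof}
In case (i), choose $x$ in the open set with $u(x)>-\infty$. Put $\psi=tu+6\chi\log|z|$, with $\chi$ a cutoff near $x$ and $t$ large. The Lelong number of $u$ at $x$ is zero, so $e^{-tu}$ is integrable near $x$ by Skoda's lemma. In case (ii), put $\psi=\frac1{2l}\log(|\sigma_1|^2+|\sigma_2|^2)$, so that $\rho+dd^c\psi\geq\rho/2$ by \eqref{eq:PL}.

In both cases $\psi\leq6\log|z|+C$ near $x$. Lemma~\ref{lem:L2} with $m=0$ and $\sigma=z_1$ gives a holomorphic function whose differential at $x$ is $dz_1$.
\end{proof}

\subsection*{Potential theory and currents}
Since $\Ric\geq0$, the volume of $M$ is infinite, by the theorem of Calabi and Yau \cite{Yau76}. By a theorem of Li \cite{Li}, every bounded subharmonic function $f$ on $M$ satisfies
\begin{equation}\label{eq:Li}
\lim_{r\to\infty}\frac1{\Vol B(o,r)}\int_{B(o,r)}\bigl(\sup_Mf-f\bigr)=0.
\end{equation}
No smoothness is needed here, since \eqref{eq:Li} also follows from the weak Harnack inequality for $\sup f-f$. A proper analytic subset of $M$ has zero capacity, so bounded subharmonic functions extend across it.

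Let $T$ be a positive $dd^c$-closed $(1,1)$-current on a compact complex surface. The complement of $\supp T$ is locally pseudoconvex \cite{FS}; see also \cite[Section~4]{Sib}. If $T$ is supported on a curve with components $C_i$, then $T=\sum h_i[C_i]$, where $h_i\geq0$ is harmonic outside a finite set \cite{Bas,HL}. A compact Riemann surface with finitely many punctures is parabolic, so the $h_i$ are constants.

\subsection*{Divisors on projective surfaces}
Divisors have real coefficients. On a smooth projective surface $X$ we use the following facts; for the first three see, for example, \cite{BHPV,Laz}.
\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=*]
\item By the Hodge index theorem, two nonzero nef classes with intersection number zero are proportional and have square zero. For the same reason, nef classes $L,C,C'$ satisfy
\[
(C\cdot C')\,L^2\leq2\,(L\cdot C)(L\cdot C').
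\]
\item If the curves $C_i$ have negative definite intersection matrix and $E=\sum a_iC_i$ satisfies $E\cdot C_i\leq0$ for all $i$, then $E$ is effective.
\item (Zariski decomposition.) An effective divisor is a sum $P+P'$ of effective divisors, where $P$ is nef, $P\cdot P'=0$, and the components of $P'$ have negative definite intersection matrix.
\item (Miyaoka--Mori \cite{MM}; see \cite[Theorem~II.5.8]{Kol}.) Let $L$ be nef, and let $\Gamma$ be a smooth irreducible curve with $K_X\cdot\Gamma<0$. Through every point of $\Gamma$ there is a rational curve $C$ with
\[
L\cdot C\leq4\,\frac{L\cdot\Gamma}{-K_X\cdot\Gamma}.
\]
\end{enumerate}

\section{Anticanonical sections and algebraic curves}\label{sec:trans}

In this section we prove the theorem when $\cK$ is large. On projective manifolds, large volume together with bounded Seshadri constants forces a fibration \cite{EKL,HK}. We need an analogue of this principle on $M$. The Wronskians in the last step are the extactic determinants of foliation theory \cite{Per}.

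\begin{proposition}\label{prop:trans}
If $\trdeg_\C\cK\geq3$, then $M$ carries a nonconstant holomorphic function.
\end{proposition}

\begin{proof}
Suppose that all holomorphic functions on $M$ are constant. Choose $f_3\in\cK$ so that $f_1,f_2,f_3$ are algebraically independent. Write $f_i=t_i/t_0$ with $t_i\in\cR_l$ and $l\geq1$, and put $f=(f_1,f_2,f_3)$. Let $B$ be a nonempty open set on which $\rho>0$, $t_0\neq0$, and $(f_1,f_2)$ are coordinates. Then $f$ embeds $B$ in $\C^3$.

\smallskip
\noindent\emph{An algebraic curve through each point.}
Fix $x\in B$. For a nonzero polynomial $P$ on $\C^3$, let $\nu(P)$ be the vanishing order of $P\circ f$ at $x$. It is finite by algebraic independence, and $\nu(PQ)=\nu(P)+\nu(Q)$. The polynomials of degree at most $d$ form a space of dimension $\binom{d+3}3$, and $\nu(P)\geq n$ imposes $\binom{n+1}2$ linear conditions. Hence $\nu(P)/\deg P$ is unbounded. By additivity, it is unbounded on irreducible polynomials.

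We can therefore choose nonproportional irreducible $P,Q$ with $\nu(P)\geq6l\deg P$ and $\nu(Q)\geq6l\deg Q$. The sections
\[
\bigl(t_0^{\deg P}P(f)\bigr)^{\deg Q},\qquad
\bigl(t_0^{\deg Q}Q(f)\bigr)^{\deg P}
\]
lie in $\cR_{l'}$, where $l'=l\deg P\deg Q$, and vanish at $x$ to order at least $6l'$. By Corollary~\ref{cor:criteria}(ii), their common zero at $x$ is not isolated. So there is an irreducible local curve $C_x\subset B$ through $x$ such that $f(C_x)$ lies in a component of the algebraic curve $\{P=Q=0\}$.

Call a subset of $M$ \emph{thin} if it lies in a countable union of proper analytic subsets. A countable union of thin sets is thin, and $B$ is not thin. Hence, after possibly exchanging $f_1$ and $f_2$, there are an integer $e$ and a set $S\subset B$ that is not thin with the following property. For $x\in S$, the function $f_1$ is nonconstant on $C_x$, and $f(C_x)$ lies in an irreducible algebraic curve of degree at most $e$.

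\smallskip
\noindent\emph{A global equation for the slopes.}
Let $\partial_1,\partial_2$ be the meromorphic vector fields on $M$ dual to $df_1,df_2$. Choose $d$ with $\binom{d+3}3>\binom{ed+2}2$. By linear algebra over the field of meromorphic functions, there are meromorphic functions $c_\alpha$ on $M$, not all zero, such that
\[
g_{ab}:=\sum_{|\alpha|\leq d}c_\alpha\,\partial_1^a\partial_2^b(f^\alpha)
\]
vanishes identically whenever $a+b\leq ed$. If $y\in B$ is not a pole of any $c_\alpha$, put $P_y(\zeta)=\sum c_\alpha(y)\zeta^\alpha$. The numbers $g_{ab}(y)$ are the derivatives of $P_y\circ f$ at $y$. By algebraic independence, the $g_{ab}$ are not all zero. Let $n>ed$ be the least value of $a+b$ with $g_{ab}\not\equiv0$, and define a nonzero meromorphic function on $M\times\PP^1$ by
\[
G(y,t)=\sum_{a+b=n}\frac{g_{ab}(y)}{a!\,b!}\,t^b.
\]

Remove the poles of the $c_\alpha$ from $S$. Let $x\in S$, and let $y\in C_x$ lie outside a suitable discrete subset. The restriction of $P_y\circ f$ to $C_x$ vanishes at $y$ to order greater than $ed$. By B\'ezout's theorem, it vanishes identically. Its $n$th Taylor coefficient in the parameter $f_1$ is $G(y,t(y))$, where $t(y)$ is the slope $df_2/df_1$ of $C_x$ at $y$. Thus the lifted curve $\widehat C_x=\{(y,t(y))\}$ lies in the zero divisor of $G$.

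This divisor has countably many irreducible components. One of them, say $Y_1$, contains $\widehat C_x$ for all $x$ in a set $S'\subset S$ that is not thin. The projection $Y_1\to M$ is proper, so its image is analytic. The image contains $S'$, and therefore equals $M$. Let $Y\to Y_1$ be a resolution of singularities. Then $Y$ is a connected surface, the map $Y\to M$ is proper, surjective and generically finite, and $t$ is a meromorphic function on $Y$.

\smallskip
\noindent\emph{Two first integrals.}
Consider the derivation $\delta=\partial_1+t\,\partial_2$ of the field of meromorphic functions on $Y$. For $j=2,3$, let $W_j$ be the Wronskian, with respect to $\delta$, of the monomials $f_1^af_j^b$ with $a+b\leq e$. We claim that $W_j\equiv0$.

Otherwise there is a proper analytic subset of $M$ over whose complement $Y\to Y_1$ is an isomorphism, $Y\to M$ is unramified, $t$ is holomorphic, and $W_j$ is holomorphic without zeros. Take $x\in S'$ outside this subset. Along $\widehat C_x$, the vector field $\delta$ is tangent to the curve and acts as $d/df_1$. On $C_x$, the functions $f_1$ and $f_j$ satisfy a polynomial relation of degree at most $e$. Hence $W_j$ vanishes on $\widehat C_x$, a contradiction.

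By the Wronskian criterion, these monomials are linearly dependent over the field $\mathcal C=\ker\delta$. Since $\delta f_1=1$, the function $f_1$ is transcendental over $\mathcal C$. Therefore $f_2$ and $f_3$ are algebraic over $\mathcal C(f_1)$, and so $\trdeg_\C\mathcal C\geq2$. Choose algebraically independent $z,w\in\mathcal C$. Both $dz$ and $dw$ annihilate $\delta$, so $dz\wedge dw=0$. Lemma~\ref{lem:dep} gives a nonconstant holomorphic function $h$ on $Y$.

Outside a proper analytic subset of $M$, the map $Y\to M$ is a finite covering. The elementary symmetric functions of the values of $h$ on its fibres are holomorphic there. By properness they are locally bounded on $M$, so they extend to $M$ and are constant. Then $h$ takes finitely many values, a contradiction.
\end{proof}

\section{Projective models and boundary curves}\label{sec:models}

In this section and the next, we assume that
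\begin{equation}\label{eq:alg}
\text{every element of $\cK$ is algebraic over $\C(f_1,f_2)$.}
\end{equation}
As in Mok's work \cite{Mok}, we use pluri-anticanonical sections to map $M$ birationally into a projective variety, and $L^2$ estimates to study the complement of the image.

\subsection*{Construction of the models}
The Jacobian
\[
J=s_0^3\,df_1\wedge df_2=s_0\,ds_1\wedge ds_2-s_1\,ds_0\wedge ds_2+s_2\,ds_0\wedge ds_1
\]
belongs to $\cR_{3k-1}$. On $M'=\{s_0J\neq0\}$, the map $F$ is a local biholomorphism into $\C^2$. Hence
\[
\mathcal Q=\{(x,x')\in M'\times M':\ x\neq x',\ F(x)=F(x')\}
\]
is a complex manifold with at most countably many components.

\begin{lemma}\label{lem:separate}
There is $f_3\in\cK$, holomorphic on $M'$, such that $f_3(x)-f_3(x')$ does not vanish identically on any component of $\mathcal Q$.
\end{lemma}

\begin{proof}
Let $(x,x')\in\mathcal Q$ and $a=F(x)$. Put
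\[
\psi=2\log\bigl(|s_1-a_1s_0|^2+|s_2-a_2s_0|^2\bigr)+\log\sum|s_i|^2.
\]
By \eqref{eq:PL}, the current $3k\rho+dd^c\psi$ is positive and dominates $F^*\FS$ on $M'$. Near each of $x$ and $x'$ we have $\psi=4\log|z|+O(1)$. Lemma~\ref{lem:L2} gives $s\in\cR_{3k}$ with $s(x)\neq0$ and $s(x')=0$. So the sections $s$ for which $s/s_0^3$ fails to separate $x$ from $x'$ form a proper closed subspace of the Fr\'echet space $\cR_{3k}$. Choose one pair in each component of $\mathcal Q$ and apply Baire's theorem.
\end{proof}

By \eqref{eq:alg}, the field
\[
\mathcal L=\C\bigl(f_1,f_2,f_3,\ J^k/s_0^{3k-1}\bigr)\subset\cK
\]
is a finite extension of $\C(f_1,f_2)$. A \emph{model} is a smooth projective surface $X$ with function field $\mathcal L$ on which $p=[1:f_1:f_2]$ is a morphism to $\PP^2$. We write $H$ for the pullback of a line. It is big and nef.

The inclusion $\mathcal L\subset\cK$ defines a meromorphic map $\Phi:M\dashrightarrow X$ with $p\circ\Phi=F$. Let $M_X$ be the set where $\Phi$ is holomorphic and locally biholomorphic. Its complement is a proper analytic subset of $M$. The map $\Phi$ is injective on $M_X$, since otherwise $f_3(x)=f_3(x')$ on a nonempty open subset of $\mathcal Q$. So $\Phi$ maps $M_X$ biholomorphically onto an open set $U_X\subset X$. Put
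\[
A_X=X\setminus U_X.
\]
This compact set is nonempty, because $M$ is connected and noncompact. A \emph{boundary curve} is an irreducible curve of $X$ contained in $A_X$. A \emph{boundary divisor} is a nonnegative combination of boundary curves.

\begin{lemma}\label{lem:models}
Let $X$ be a model.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $\mu:X'\to X$ is a composition of point blow-ups, then $M_X\setminus M_{X'}$ is finite, and $\mu_*$ takes boundary divisors to boundary divisors.
\item For every irreducible curve $E\subset M$, there is such an $X'$ with $E\cap M_{X'}\neq\varnothing$.
\item One has $-kK_X\sim H+B-N$, where $B$ is effective and $N$ is a boundary divisor. The number $H\cdot N$ is unchanged under blow-ups.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map $\mu^{-1}$ is a local biholomorphism outside a finite set, and $\Phi$ is injective on $M_X$. This gives the first assertion. It also shows that if a curve meets $U_X$, then its strict transform meets $U_{X'}$.

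(ii) If $\Phi$ contracts $E$ to a point, blow up that point. By the chain rule, the vanishing order of the Jacobian of $\Phi$ along $E$ drops by at least one. So after finitely many steps $E$ is not contracted. Near a general point of $E$, the map then has the form $(z,w)\mapsto(z^e,w)$. It is injective on a dense open set, so $e=1$.

(iii) The expression
\[
\tau=\bigl(J^k/s_0^{3k-1}\bigr)\,(df_1\wedge df_2)^{-k}
\]
defines a rational section of $K_X^{-k}$. Under $\Phi:M_X\to U_X$, the sections $\tau,f_1\tau,f_2\tau$ correspond to $s_0,s_1,s_2$. Hence they are holomorphic on $U_X$. Let $H_0,H_1,H_2$ be the pullbacks of the coordinate lines. Write $\operatorname{div}\tau-H_0=B-N$, with $B$ and $N$ effective and without common components. The three sections have divisors $H_i+B-N$, and no curve lies in all three $H_i$. Therefore no component of $N$ meets $U_X$.

The divisor $N$ of a blow-up pushes forward to the divisor $N$ of $X$. The last assertion follows from the projection formula.
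\end{proof}

\subsection*{Currents on the complement}
We do not know that $A_X$ is analytic. The following weaker statement is enough.

\begin{proposition}\label{prop:currents}
A model $X$ has only finitely many boundary curves. Every positive $dd^c$-closed $(1,1)$-current on $X$ supported in $A_X$ is the current of integration on a boundary divisor.
\end{proposition}

\begin{proof}
Let $Z\subset A_X$ be the closure of the union of the supports of all such currents. It contains every boundary curve. By the facts on currents in Section~\ref{sec:prelim}, it suffices to show that $Z$ lies in an algebraic curve. The set $X\setminus Z$ is the interior of an intersection of locally pseudoconvex open sets, so it is locally pseudoconvex.

Choose a nonconstant polynomial $q$ such that $p$ is a finite unramified covering over $\C^2\setminus\{q=0\}$. Let $X^0$ be the preimage of this set, and put
\[
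\sigma=s_0\cdot J\cdot\bigl(s_0^{\deg q}q(F)\bigr),\qquad M^0=\{\sigma\neq0\}.
\]
Each of the three factors is a holomorphic pluri-anticanonical section. Since $p\circ\Phi=F$, we have $M^0\subset M_X$ and $\Phi(M^0)\subset X^0\setminus Z$. Let $W$ be the component of $X^0\setminus Z$ containing the connected set $\Phi(M^0)$.

The domain $W$ is locally pseudoconvex in the affine surface $X^0$, so it is Stein. Regard it as a Riemann domain over $\C^2$ by means of $p$. By Oka's theorem, its boundary distance $d<\infty$ has $-\log d$ plurisubharmonic. Let $\mathcal H$ be the Hilbert space of holomorphic functions on $W$ with
\[
\|h\|^2=\int_W|h|^2\,d^3\,(1+|p|^2)^{-3}<\infty,
\]
where the integral is taken against the pullback of Lebesgue measure.

\smallskip
\noindent\emph{A function that is unbounded at every boundary point.}
Let $x\in W$ be close to a point $y\in\partial W\cap X^0$, and write $r=d(x)$ and $a=p(x)$. Let $\chi$ be a cutoff supported in the ball of radius $r/2$ about $x$, equal to one on the ball of radius $r/4$, with $|d\chi|\leq C/r$. Apply \eqref{eq:hormander} on $W$, whose canonical bundle is trivial, with
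\[
\psi=-3\log d+4\log|p-a|+\log(1+|p|^2).
\]
We obtain $g$ with $\bar\partial g=\bar\partial\chi$ and
\[
\int_W|g|^2e^{-\psi}\leq C\,r^{-2}\,r^3\,r^{-4}\,r^4=Cr.
\]
In particular $g(x)=0$. Since $|p-a|^4\leq C(1+|p|^2)^2$, the holomorphic function $\chi-g$ equals one at $x$ and has squared norm at most $Cr$. So the norm of evaluation at $x$ tends to infinity as $x\to y$.

By the Banach--Steinhaus theorem, the functions unbounded near $y$ form a residual subset of $\mathcal H$. Letting $y$ run through a countable dense set, we find one $h\in\mathcal H$ that is unbounded near every point of $\partial W\cap X^0$.

\smallskip
\noindent\emph{This function belongs to $\cK$.}
Work in a relatively compact coordinate ball of $M$, with $K_M$ trivialized. Constants may depend on the ball and on $h$. Let $x\in M^0$ and $t=|\sigma(x)|$. On the ball of radius $ct$ about $x$ we have $|\sigma|\geq t/2$, and hence $|s_0|,|J|\geq ct$. On that ball,
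\[
|F|\leq Ct^{-1},\quad |DF|\leq Ct^{-2},\quad |D^2F|\leq Ct^{-3},\quad |\det DF|\geq ct,
\]
so that $|(DF)^{-1}|\leq Ct^{-3}$. By the inverse function theorem, $F$ is injective on the ball of radius $ct^6$ about $x$, and the image contains the ball of radius $ct^9$ about $F(x)$. Composing the local inverse with $\Phi$ shows that
\[
d(\Phi(x))\geq ct^9.
\]
The mean value inequality on the ball of half this radius gives
\[
|h(\Phi(x))|^2\leq C\,t^{-36}\,t^{-27}\,t^{-6}=Ct^{-69}.
\]
Thus $\sigma^{35}\,(h\circ\Phi)$ is locally bounded on $M$ and extends to a holomorphic section. Therefore $h\circ\Phi\in\cK$.

\smallskip
\noindent\emph{Conclusion.}
By \eqref{eq:alg}, there are polynomials $b_0\neq0,b_1,\dots,b_n$ with
\[
b_0(p)h^n+b_1(p)h^{n-1}+\dots+b_n(p)=0
\]
on $\Phi(M^0)$, and hence on $W$. So $h$ is bounded near each point of $X^1=X^0\setminus\{b_0(p)=0\}$. Consequently $\partial W$ does not meet $X^1$. Since $X^1$ is connected and meets $W$, it lies in $W$. Thus $Z$ lies in the curve $X\setminus X^1$.
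\end{proof}

\section{Nef divisors at infinity}\label{sec:nef}

So far we have used only completeness and the positivity of $K_M^{-1}$. We now bring in the Riemannian consequences of $\Ric\geq0$.

\subsection*{A Hodge index argument}
Let $\Delta$ be the Laplacian of $M$. On $M'$, put $e_F=\Delta\log(1+|F|^2)$. This is a constant multiple of the energy density of $F$ as a map to $\PP^2$.

\begin{proposition}\label{prop:hodge}
Let $Y\subset M'$ be the complement of a proper analytic subset of $M$, and let $0\leq\chi\in C_c^\infty(M)$. There is no smooth function $v$ on $Y$ that is bounded above and satisfies $\Delta v\geq e_F-\chi$.
\end{proposition}

\begin{proof}
Suppose that $v$ exists. We may assume $v\leq0$.

\smallskip
\noindent\emph{The nonparabolic case.}
Suppose that $M$ has a positive Green function. Then $\Delta w=\chi$ has a solution $w\leq0$. For $a\in\C^3$, put
\[
\phi_a=e^{(v+w)/2}\,\frac{a_0+a_1f_1+a_2f_2}{(1+|F|^2)^{1/2}}.
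\]
For $a\neq0$, the function $\log|\phi_a|^2$ is subharmonic on $Y$. Hence $|\phi_a|^2$ extends to a bounded subharmonic function on $M$. By \eqref{eq:Li}, it converges to the constant $Q(a)=\sup|\phi_a|^2>0$ in the sense of $L^1$ averages over $B(o,r)$.

In particular, $Q$ is a limit of Hermitian forms, so it is a positive definite Hermitian form. Choose $a,b$ orthonormal for $Q$. By polarization, $\phi_a\overline{\phi_b}$ converges to zero in the same sense. But $|\phi_a|,|\phi_b|\leq1$, so
\[
|\phi_a\overline{\phi_b}|\geq|\phi_a|^2|\phi_b|^2\geq|\phi_a|^2+|\phi_b|^2-1.
\]
The averages of the right side tend to one, a contradiction.

\smallskip
\noindent\emph{The parabolic case.}
Since $M\setminus Y$ has zero capacity, $Y$ is parabolic too. So there are Lipschitz functions $0\leq\eta_j\leq1$ with compact support in $Y$ such that
\begin{equation}\label{eq:parabolic}
\eta_j\to1\ \text{pointwise},\qquad \int_Y|\nabla\eta_j|^2\to0.
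\end{equation}
For $\epsilon>0$, integration by parts gives
\begin{align*}
\int_Y\eta_j^2e^{\epsilon v}\Delta v
&=-\epsilon\int_Y\eta_j^2e^{\epsilon v}|\nabla v|^2
-2\int_Y\eta_je^{\epsilon v}\langle\nabla\eta_j,\nabla v\rangle\\
&\leq\frac1\epsilon\int_Y|\nabla\eta_j|^2.
\end{align*}
Let $j\to\infty$ and then $\epsilon\to0$. We obtain $\int_Ye_F\leq\int_M\chi<\infty$. By Lemma~\ref{lem:vol}, the volume of $Y$ is finite. This is impossible, since $M$ has infinite volume.
\end{proof}

The next proof uses the Hahn--Banach duality between $dd^c$-closed currents and curvature, as in \cite[Proposition~2.1]{Sib} and \cite{DDK}.

\begin{corollary}\label{cor:nef}
Every model carries a nonzero nef boundary divisor.
\end{corollary}

\begin{proof}
Let $C_1,\dots,C_n$ be the boundary curves, where $n\geq0$. Their intersection matrix has nonnegative off-diagonal entries. By the Perron--Frobenius theorem, if $n\geq1$ then its largest eigenvalue has an eigenvector with nonnegative entries. If this eigenvalue is nonnegative, the corresponding divisor is nef, and we are done.

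Suppose instead that the matrix is negative definite or that $n=0$. By (S2), there is a boundary divisor $E$ with $(H+E)\cdot C_i=-1$ for all $i$. Write $[E]=\theta_E+dd^cg$, where $\theta_E$ is smooth and $g$ is bounded above and smooth off $\supp E$. Put $\theta=p^*\FS+\theta_E$.

Let $\mathcal P$ be the weakly compact convex set of positive $(1,1)$-currents supported in $A_X$ that have mass one for a fixed K\"ahler form. The minimax theorem gives
\[
\inf_{\varphi\in C^\infty(X)}\ \max_{T\in\mathcal P}\ \langle T,\theta+dd^c\varphi\rangle
=\sup_{T\in\mathcal P}\ \inf_{\varphi\in C^\infty(X)}\ \langle T,\theta+dd^c\varphi\rangle.
\]
The infimum on the right is $-\infty$ unless $dd^cT=0$. In that case $T=\sum a_i[C_i]$ by Proposition~\ref{prop:currents}, and the infimum is $-\sum a_i$. The mass condition keeps $\sum a_i$ away from zero. So the right side is negative.

Testing with currents supported at one point, we find $\varphi$ such that $\theta+dd^c\varphi<0$ on $A_X$, and hence near $A_X$. On $U_X$ we have
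\[
dd^c(g-\varphi)=p^*\FS-(\theta+dd^c\varphi).
\]
The right side dominates $p^*\FS$ outside a compact subset of $U_X$. Since $\Phi:M_X\to U_X$ is biholomorphic, this subset corresponds to a compact subset of $M_X$. Then $v=(g-\varphi)\circ\Phi$ contradicts Proposition~\ref{prop:hodge} with $Y=M_X\cap M'$.
\end{proof}

\subsection*{An estimate that is stable under blow-up}
Fix a model $X_0$. Let $\Lambda\geq0$ be the number $H\cdot N$ of Lemma~\ref{lem:models}(iii).

\begin{proposition}\label{prop:uniform}
Every model $X$ obtained from $X_0$ by blow-ups carries a nef boundary divisor $D$ with
\begin{equation}\label{eq:uniform}
D\cdot H=1,\qquad \Lambda D^2-kK_X\cdot D\geq1.
\end{equation}
\end{proposition}

\begin{proof}
If $P$ is a nonzero effective nef divisor, then $H\cdot P>0$ by (S1). Lemma~\ref{lem:models}(iii) gives
\begin{equation}\label{eq:KP}
-kK_X\cdot P\geq H\cdot P-N\cdot P.
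\end{equation}

Suppose first that the nef part $P$ in the Zariski decomposition of $N$ is nonzero. Then $P$ is a boundary divisor, $N\cdot P=P^2$, and $t=H\cdot P\leq H\cdot N=\Lambda$. For $D=P/t$, inequality \eqref{eq:KP} reads $-kK_X\cdot D\geq1-tD^2$. This implies \eqref{eq:uniform}.

Otherwise $N=0$, or its components have negative definite intersection matrix. Take the divisor given by Corollary~\ref{cor:nef}. By (S2), we can add to it a nonnegative combination of the components of $N$ so that the sum $P$ is orthogonal to each of them. Then $P$ is a nonzero nef boundary divisor with $N\cdot P=0$. By \eqref{eq:KP}, the divisor $D=P/(H\cdot P)$ satisfies \eqref{eq:uniform}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first build a compatible system of nef boundary divisors on a tower of models. We then distinguish two cases according to the limit of their squares. Such systems are the nef Weil classes of \cite{BFJ}, but we need only elementary facts about them.

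\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:trans}, we may assume \eqref{eq:alg}. The set $M\setminus M_{X_0}$ contains at most countably many irreducible curves. By Lemma~\ref{lem:models}, there is a tower of models
\[
X_0\longleftarrow X_1\longleftarrow X_2\longleftarrow\cdots,
\]
each obtained from the previous one by finitely many blow-ups, such that
\begin{equation}\label{eq:exhaust}
\text{every irreducible curve of $M$ meets $M_{X_j}$ for all large $j$.}
\end{equation}
We write $\mu$ for any of the maps $X_i\to X_j$.

Let $\mu:X'\to X$ be a single blow-up with exceptional curve $E$. If $D'$ is nef on $X'$, then $D=\mu_*D'$ is nef. With $m=D'\cdot E\geq0$, we have
\begin{equation}\label{eq:push}
D'=\mu^*D-mE,\quad D^2=D'^2+m^2,\quad -K_X\cdot D=-K_{X'}\cdot D'+m.
\end{equation}
Hence \eqref{eq:uniform} is preserved by pushforward.

On each $X_j$, the nef boundary divisors satisfying \eqref{eq:uniform} form a compact set. Indeed, there are finitely many boundary curves. Since $H$ is big, the condition $D\cdot H=1$ bounds the degree of a nef divisor $D$ against an ample class. These compact sets are nonempty by Proposition~\ref{prop:uniform}, so their inverse limit is nonempty. We thus obtain nef boundary divisors $D_j$ on $X_j$ that satisfy \eqref{eq:uniform} and
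\[
\mu_*D_i=D_j\qquad(i\geq j).
\]
By \eqref{eq:push}, the numbers $D_j^2$ decrease to a limit $a\geq0$.

\smallskip
\noindent\emph{The case $a>0$.}
Put $\epsilon=a/4$. The class $D_j-\epsilon H$ has positive square and positive intersection with $D_j$. It is therefore big, and contains a closed positive current $S_j$. Choose $u_j\in L^1(X_j)$ with
\[
dd^cu_j=S_j+\epsilon\,p^*\FS-[D_j].
\]
Then $u_j$ is plurisubharmonic on $U_{X_j}$.

Regard $u_j$ as a function on $X_0$, and write $[D_0]=\theta+dd^cg$ with $\theta$ smooth. Since $\mu_*D_j=D_0$, the function $\varphi_j=u_j+g$ satisfies
\[
\theta+dd^c\varphi_j\geq\epsilon\,p^*\FS\quad\text{on }X_0.
\]
Normalize $u_j$ by $\sup\varphi_j=0$. A subsequence of the $\varphi_j$ converges in $L^1(X_0)$ to a quasi-plurisubharmonic function $\varphi$ satisfying the same inequality. On $M_{X_0}$, the function $u=(\varphi-g)\circ\Phi$ is plurisubharmonic, and $dd^cu\geq\epsilon F^*\FS$.

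We claim that $u$ is bounded above near each point $x\in M\setminus M_{X_0}$. Choose a closed coordinate bidisc $\overline{\mathbb D}\times\overline{\mathbb D}$ centred at $x$ such that $\partial\mathbb D\times\overline{\mathbb D}\subset M_{X_0}$. By \eqref{eq:exhaust} and Lemma~\ref{lem:models}(i), for large $j$ only finitely many points of the bidisc lie outside $M_{X_j}$. Plurisubharmonic functions on a surface extend across isolated points. So $u_j\circ\Phi$ is plurisubharmonic near the whole bidisc. The maximum principle in the first variable gives
\[
\sup_{\mathbb D\times\mathbb D}u_j\circ\Phi
\leq\sup_{\partial\mathbb D\times\overline{\mathbb D}}(-g\circ\Phi)<\infty.
\]
This bound does not depend on $j$, which proves the claim.

Thus $u$ extends to a plurisubharmonic function on $M$. Corollary~\ref{cor:criteria}(i) gives a nonconstant holomorphic function.

\smallskip
\noindent\emph{The case $a=0$.}
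For large $j$, inequality \eqref{eq:uniform} gives $-K_{X_j}\cdot D_j\geq1/(2k)$. Put
\[
\epsilon_j=D_j^2+1/j,\qquad L_j=D_j+\epsilon_jH.
\]
Then $\epsilon_j$ decreases to zero, $L_j$ is nef, and
\[
L_j^2\geq2\epsilon_j,\qquad \frac{L_j\cdot D_j}{-K_{X_j}\cdot D_j}<4k\epsilon_j.
\]
The last inequality, with a positive denominator, remains true when $D_j$ is replaced by a smooth very ample curve $\Gamma$ whose ray is close to that of $D_j$. There are at most countably many curves of negative square, so some point of $\Gamma$ lies on none of them. By (S4), there is an irreducible nef curve $C_j$ through that point with
\begin{equation}\label{eq:small}
L_j\cdot C_j\leq16k\epsilon_j.
\end{equation}
In particular, $1\leq H\cdot C_j\leq16k$ and $D_j\cdot C_j\to0$.

For $i\geq j$, the projection formula gives $L_i\cdot\mu^*C_j\leq L_j\cdot C_j$. By (S1) and \eqref{eq:small},
\[
C_i\cdot\mu^*C_j\leq\frac{2\,(16k\epsilon_i)(16k\epsilon_j)}{2\epsilon_i}=256k^2\epsilon_j.
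\]
Fix $j$ so large that the right side is less than one, and write $C=C_j$. The left side is a nonnegative integer, so $C_i\cdot\mu^*C=0$ for all $i\geq j$. By (S1), $C^2=0$, and $\mu^*C$ is numerically equivalent to $\frac{H\cdot C}{H\cdot C_i}\,C_i$. Therefore
\[
0\leq D_j\cdot C=D_i\cdot\mu^*C\leq16k\,D_i\cdot C_i\longrightarrow0\qquad(i\to\infty).
\]
Hence $D_i\cdot\mu^*C=0$ for all $i\geq j$. By (S1), $D_i^2=0$, and then \eqref{eq:push} gives
\begin{equation}\label{eq:stable}
D_i=\mu^*D_j\qquad(i\geq j).
\end{equation}

The classes of $C$ and $D_j$ are proportional, so $K_{X_j}\cdot C<0$. By adjunction, $C$ is a smooth rational curve of square zero. It is therefore a fibre of a morphism $\beta:X_j\to\Sigma$ onto a smooth projective curve, with connected fibres. The divisor $D_j$ is effective, $D_j\cdot C=0$, and $D_j^2=0$. By Zariski's lemma, it is a combination of full fibres; see \cite{BHPV} for both facts.

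Choose $b\in\Sigma$ with $\beta^{-1}(b)\subset\supp D_j$, and a nonconstant rational function on $\Sigma$ whose only pole is $b$. Let $h\in\mathcal L$ be its pullback. By \eqref{eq:stable}, the poles of $h$ on $X_i$ lie in $\supp D_i\subset A_{X_i}$. So $h$, as a meromorphic function on $M$, is holomorphic on $M_{X_i}$ for every $i\geq j$. By \eqref{eq:exhaust}, it has no polar curve. Hence $h$ is a nonconstant holomorphic function on $M$.
\end{proof}

\begin{remark}\label{rem:sharp}
\textup{Two examples show the role of the hypotheses.}

\textup{Give $\C$ the cigar metric, and take its product with a flat copy of $\C$. Let $\mathbb Z^2$ act on the flat factor by a lattice of translations, and on the cigar by rotations through a character of infinite order. The quotient is complete, with nonnegative sectional curvature and positive scalar curvature. Its Ricci form has rank one. It is the total space of a nontorsion line bundle of degree zero over an elliptic curve. Taylor expansion along the zero section shows that its holomorphic functions are constant.}

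\textup{The complement of a point in $\PP^2$ has a complete K\"ahler metric of finite volume and a positive anticanonical bundle, but only constant holomorphic functions. So the Riemannian input in Section~\ref{sec:nef} cannot be replaced by positivity of $K_M^{-1}$.}
\end{remark}

\appendix
\section{Dependent meromorphic functions}\label{app:dep}

The following lemma is a case of the classical theory of dependent meromorphic functions, due to Thimm and Stein. We include a proof.

\begin{lemma}\label{lem:dep}
Let $z,w$ be algebraically independent meromorphic functions on a connected complex surface $Y$. If $dz\wedge dw=0$, then $Y$ carries a nonconstant holomorphic function.
\end{lemma}

\begin{proof}
Consider $G=(z,w):Y\dashrightarrow\PP^1\times\PP^1$, which has rank at most one. We use the following observation. Suppose that $G$ is holomorphic near a local curve $C$ and nonconstant on it. Near a point where $G|_C$ is an immersion, $G$ has constant rank one. So it maps a neighbourhood of that point into $G(C)$.

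Suppose that $G$ has a point of indeterminacy. After finitely many blow-ups over that point, some exceptional curve is mapped onto an algebraic curve. By the observation and the identity theorem, the whole image of $G$ lies in that curve. This contradicts algebraic independence. So $G$ is holomorphic.

Given $y\in Y$, choose a smooth curve germ through $y$ on which $G$ is nonconstant. Its image is an irreducible curve germ $\Gamma_y$. By the observation and the identity theorem, $G$ maps a neighbourhood of $y$ into $\Gamma_y$. By the Riemann extension theorem, $G$ lifts there to the normalization of $\Gamma_y$. The lift is nonconstant, hence open. In particular, $\Gamma_y$ depends only on $y$.

The set of all irreducible curve germs in $\PP^1\times\PP^1$, with normalizations as charts, is a Hausdorff complex manifold of dimension one. We have shown that $y\mapsto\Gamma_y$ is an open holomorphic map from $Y$ into one of its components $\Sigma$. If $\Sigma$ were compact, its image in $\PP^1\times\PP^1$ would be an algebraic curve containing $G(Y)$. Hence $\Sigma$ is an open Riemann surface. By the Behnke--Stein theorem it carries a nonconstant holomorphic function, which we pull back to $Y$.
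\end{proof}

\section{A volume bound on parabolic K\"ahler surfaces}\label{app:vol}

The next lemma replaces the Hodge index inequality on a parabolic surface. Its last step is the usual bound for the absolutely continuous mass of a closed positive current; compare \cite{Bou}.

\begin{lemma}\label{lem:vol}
Let $(Y,\omega)$ be a K\"ahler surface with cutoffs as in \eqref{eq:parabolic}. Let $F:Y\to\PP^2$ be a local biholomorphism with $\int_Y|dF|^2<\infty$. Then $Y$ has finite volume.
\end{lemma}

\begin{proof}
Define a positive $(1,1)$-current on $\PP^2$ by $\langle T,\alpha\rangle=\int_YF^*\alpha\wedge\omega$. The integral converges because the energy is finite. The current $T$ is the form with $L^1$ coefficients given by
\begin{equation}\label{eq:sum}
T(y)=\sum_{x\in F^{-1}(y)}(dF_x^{-1})^*\omega_x.
\end{equation}
For a smooth $1$-form $\gamma$ on $\PP^2$, Stokes' theorem and $d\omega=0$ give
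\[
\left|\int_Y\eta_j\,F^*d\gamma\wedge\omega\right|
=\left|\int_Yd\eta_j\wedge F^*\gamma\wedge\omega\right|
\leq C\,\|\nabla\eta_j\|_{L^2}\|dF\|_{L^2}\longrightarrow0.
\]
By dominated convergence, $\langle T,d\gamma\rangle=0$. So $T$ is closed.

Average $T$ over $U(3)$ against an approximate identity. This gives smooth closed semipositive forms $T_\nu$ in the class $\{T\}$. They converge to $T$ in $L^1$, and almost everywhere along a subsequence. All terms in \eqref{eq:sum} are positive, so $T\wedge T$ dominates the sum of their squares pointwise. Fatou's lemma now gives
\[
\int_Y\omega^2\leq\int_{\PP^2}T\wedge T
\leq\liminf_{\nu\to\infty}\int_{\PP^2}T_\nu^2=\{T\}^2<\infty.\qedhere
\]
\end{proof}

\end{document}
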